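\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Minimal surfaces of every genus in asymptotically flat spaces]{Embedded minimal surfaces of every genus in asymptotically flat spaces}
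\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textsl{Mathematics Subject Classification (MSC 2020):} Primary 53A10; Secondary 53C42, 83C99.}

\begin{abstract}
We prove that every asymptotically flat 3-manifold contains, outside any given compact set, properly embedded minimal catenoids and properly embedded minimal surfaces of every genus, all of finite total curvature. In fact, each non-degenerate embedded minimal surface of finite, non-zero total curvature in $\R^3$ has a counterpart in each asymptotically flat end. No hypothesis is made on curvature, mass or symmetry. Any power rate of decay of the metric is allowed, while the result fails for logarithmic decay.
\end{abstract}

\maketitle

\section{Introduction}

Minimal surfaces have been a basic tool in the study of isolated gravitational systems since Schoen and Yau used them to prove the Positive Mass Theorem \cite{SY79}. Much of what has been learnt about unbounded minimal surfaces in asymptotically flat spaces takes the form of an obstruction. For instance, an asymptotically Schwarzschildean 3-manifold of non-negative scalar curvature and positive mass contains no complete, non-compact, properly embedded \textsl{stable} minimal surface \cite{Car16, CCE16}. This raises the question of which unstable minimal surfaces such spaces do contain. For planes there is the following answer.

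\begin{theorem}[Chodosh--Ketover \cite{CK18}]\label{thm:CK}
In an asymptotically flat 3-manifold without closed embedded minimal surfaces, every point lies on a complete, properly embedded minimal plane.
\end{theorem}

Mazet and Rosenberg \cite{MR22} showed that one can prescribe three points, or a tangent plane, and asked in which ambient manifolds one can construct catenoids. Here the available evidence was discouraging. Carlotto and Mondino \cite{CM17} proved that the ADM mass obstructs the deformation of a large Euclidean catenoid by normal graphs that tend to zero along the ends. They took this as an indication that minimal surfaces are far more constrained in asymptotically Schwarzschildean spaces than in $\R^3$. To our knowledge, the existing examples with several ends or positive genus rely either on the symmetries of the Schwarzschild metric \cite{BM21, CLY23} or on the presence of an exactly flat region \cite{CS16}.

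In this article we show that catenoids, and surfaces of every genus, exist in all asymptotically flat spaces. Let $\Sigma\subset\R^3$ be a complete, connected, embedded minimal surface of finite total curvature, other than a plane, placed so that its ends are horizontal. We call $\Sigma$ a \textsl{non-degenerate model} if its bounded Jacobi fields are all generated by translations and by rotations about the vertical axis. The catenoid has this property. So does the Costa--Hoffman--Meeks surface \cite{HM90}, which has three ends and any prescribed genus $k\geq1$: its space of bounded Jacobi fields has dimension four, by Nayatani \cite{Nay92, Nay93} for $k\leq 37$ and by Morabito \cite{Mor09} for all $k$.

Asymptotic flatness of class $C^k$ means that $g-\delta$ decays like $|x|^{-\tau}$ for \textsl{some} $\tau>0$, with the corresponding decay of $k$ derivatives. An \textsl{$\eps$-perturbation} of $\Sigma$ is a properly embedded graph over $\Sigma$ whose defining function has size at most $\eps$ in a norm that allows sublinear growth. Precise definitions are given in Section \ref{sec:setup}. Our main result is the following.

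\begin{theorem}\label{thm:main}
Let $(M,g)$ be an asymptotically flat 3-manifold of class $C^\infty$ and let $\Sigma$ be a non-degenerate model. Outside any compact subset of $M$ there is a complete, properly embedded minimal surface which is diffeomorphic to $\Sigma$ and has finite total curvature and quadratic area growth. In suitable coordinates, it can be taken to be an arbitrarily small perturbation of $\Sigma$.

In particular, $(M,g)$ contains infinitely many properly embedded minimal annuli and, for every $k\geq 1$, infinitely many properly embedded minimal surfaces of genus $k$ with three ends.
\end{theorem}

In two cases we can also prescribe the scale of the surface, and only two derivatives of the metric are needed.

\begin{theorem}\label{thm:cat}
Let $(M,g)$ be asymptotically flat of class $C^2$ and rate $\tau\in(0,1)$. For every sufficiently large $\lambda$ there is a properly embedded minimal annulus $\Gamma_\lambda\subset M$ such that, in the chart at infinity and up to a rotation, $\lambda^{-1}\Gamma_\lambda$ is an $O(\lambda^{-\tau})$-perturbation of the catenoid of unit neck centered at the origin.
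\end{theorem}

\begin{theorem}\label{thm:schw}
Let $(M,g)$ be asymptotically Schwarzschildean of mass $m\neq0$ and let $\Sigma$ be a non-degenerate model. For every sufficiently large $\lambda$ and every $\nu\in S^2$ there is a properly embedded minimal surface $\Gamma_{\lambda,\nu}\subset\{|x|>\lambda\}$ such that $\lambda^{-1}\Gamma_{\lambda,\nu}$ is the image of an $O(\lambda^{-1})$-perturbation of $\Sigma$ under a rigid motion taking the vertical direction to $\nu$.
\end{theorem}

Three comments on these statements are in order.

\begin{remark}
There is no conflict with \cite{CM17}. The obstruction found there comes from pairing the equation with the Jacobi field of dilations, which grows logarithmically, and it requires the perturbation to vanish at infinity. Our ends all bend along one minimal plane of the ambient metric. They are also free to change their heights and to acquire a common logarithmic term. This removes that obstruction and keeps the surface embedded.
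\end{remark}

\begin{remark}
Since $\R^3$ is itself asymptotically flat, a result of this generality can only produce topological types that occur in $\R^3$. In particular, by \cite{Sch83}, three is the least number of ends that can be guaranteed for surfaces of positive genus and finite total curvature. We make no claim about degenerate models.
\end{remark}

\begin{remark}
The rate $\tau$ may be far below the threshold $1/2$ needed to define the mass, and the proof of Theorem \ref{thm:main} only uses the decay of a finite number of derivatives, depending on $\tau$. Some rate is necessary, however. In Section \ref{sec:slow} we give a metric with logarithmic decay, to which Theorem \ref{thm:CK} applies as stated in \cite{CK18}, for which every connected, properly embedded minimal surface of quadratic area growth has only one end.
\end{remark}

Let us describe the proofs. A Lyapunov--Schmidt reduction leaves at most three equations, namely the vanishing of a horizontal force and of a vertical torque. The linear analysis is of the kind familiar from \cite{PR96, DKW13}. For a catenoid there is no torque, and the force is a tangent vector field on the sphere of possible axes. It must vanish somewhere, which gives Theorem \ref{thm:cat}.

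For a general model we use the variational form of the reduction, as in \cite{AM06, PX09}. We have to find a critical point of a function $\Phi$ on the non-compact group of horizontal rigid motions, with no information on the shape of the metric. We shrink the model until it resembles a multiple plane and establish two facts. First, $\Phi$ is almost constant when the neck travels along a very large circle, because the logarithmic growths of the ends add up to zero. Second, $\Phi$ has a definite oscillation if the Ricci curvature in the normal direction is non-zero at one point of the plane. Together they force an interior extremum. A point-picking argument then shows that every end which is not eventually flat contains a plane where this argument survives the nonlinear errors.

\section{Setting and recollections}\label{sec:setup}

\subsection{Asymptotically flat data}

All metrics are smooth. We write $e=O_k(A|x|^{-d})$ if the Cartesian components of the tensor $e$ satisfy $|\partial^je|\leq CA|x|^{-d-j}$ for $0\le j\leq k$, and we use $o_k$ similarly. A Riemannian 3-manifold $(M,g)$ is \textsl{asymptotically flat of class $C^k$ and rate $\tau>0$} if it has an end diffeomorphic to $\{x\in\R^3:|x|\geq r_0\}$, $r_0\geq1$, on which
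\[
g=\delta+O_k(|x|^{-\tau}).
\]
It is of class $C^\infty$ if this holds for all $k$ with the same $\tau$. It is \textsl{asymptotically Schwarzschildean} of mass $m$ if
\[
g=\Big(1+\frac{m}{2|x|}\Big)^4\delta+o_2(|x|^{-1}),
\]
a class which includes that of \cite{CM17}. The rest of $M$ plays no role, and may have boundary or other ends.

Lowering the rate if necessary, we fix $\tau\in(0,1)$ and set $\gamma=\tau/3$. Let $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $\sE^k$ be the space of smooth symmetric 2-tensors $h$ on all of $\R^3$ with
\[
\|h\|_k:=\sum_{j\leq k}\sup_{\R^3}\,\langle x\rangle^{\tau+j}|\partial^jh|<\infty .
\]

\subsection{Graphs over a Euclidean model}\label{subs:model}

Write $x=(y,z)\in\R^2\times\R$ and $r=\langle y\rangle$, and fix a non-degenerate model $\Sigma$ with $n\geq2$ ends. We recall some standard facts (see \cite{Sch83, HK97}). For some $\rho\geq2$ the core $\Sigma^c=\Sigma\cap\{|y|\leq\rho\}$ is compact, and the rest of $\Sigma$ consists of the graphs over $\{|y|>\rho\}$ of functions $U_1>\dots>U_n$ with $|\nabla U_i|\leq1$ and
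\begin{equation}\label{eq:ends}
U_i(y)=a_i\log|y|+b_i+\frac{c_i\cdot y}{|y|^2}+O_k(|y|^{-2})\qquad\text{for all }k.
\end{equation}
An expansion of this form holds for every Euclidean minimal graph over an exterior domain whose gradient tends to zero. By the half-space theorem, $\fa:=\sum_ia_i^2>0$. By the maximum principle at infinity \cite{LR88},
\begin{equation}\label{eq:gap}
\inf\,(U_i-U_{i+1})>0 .
\end{equation}
Moreover we may assume that
\begin{equation}\label{eq:balance}
\sum_ia_i=0,\qquad\sum_ic_i=0,\qquad\sum_ib_i=0.
\end{equation}
The first two identities are the balancing of vertical force and of horizontal torque. The third is arranged by a vertical translation.

On $\R^2$, on an exterior domain or on $\Sigma$, let $\sW^k_d$ be the weighted Sobolev space with norm
\[
\|f\|_{\sW^k_d}^4=\sum_{j\leq k}\int|r^{j-d}\nabla^jf|^4\,r^{-2}.
\]
We have $|f|+r|\nabla f|\leq C\|f\|_{\sW^2_d}\,r^d$. A function which is $O(r^{d'})$ for some $d'<d$ belongs to $\sW^0_d$, and $\sW^0_d\subset L^1$ when $d<-2$.

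Fix a smooth vector field $X$ along $\Sigma$ which is nowhere tangent and equals $\pm e_3$ on each end. For a function $\varphi$ on $\Sigma$, let $\Sigma_\varphi$ be the surface parametrized by $p\mapsto p+\varphi(p)X(p)$. On the $i$-th end we write $\varphi X=\varphi_i(y)e_3$, so that the $i$-th end of $\Sigma_\varphi$ is the graph of $U_i+\varphi_i$. We call $\Sigma_\varphi$ an \textsl{$\eps$-perturbation} of $\Sigma$ if this parametrization is a proper embedding and $\|\varphi\|_{\sW^2_{1-2\gamma}}\leq\eps$. In a metric $\delta+h$ with $h\in\sE^2$ small, such a surface is complete and has quadratic area growth. It also has finite total curvature $\int|A|^2$, because on the ends
\[
|A|\leq C(|\nabla^2U_i|+|\nabla^2\varphi_i|+|\partial h|)\in L^2.
\]

\subsection{Notations}

Fix a smooth positive measure on $\Sigma$ which equals $dy$ on each end. Integrals over $\Sigma$ refer to this measure unless the Euclidean area element $dA$ is displayed. We define the operator $H(h,\varphi)$ by
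\begin{equation}\label{eq:defH}
\frac{d}{ds}\Big|_{s=0}\Area_{\delta+h}(\Sigma_{\varphi+s\psi})=-\int_\Sigma H(h,\varphi)\,\psi\qquad\text{for }\psi\in C^\infty_c(\Sigma).
\end{equation}
It is a nowhere vanishing multiple of the mean curvature of $\Sigma_\varphi$ in the metric $\delta+h$. We write its linearization at $(0,0)$ as $\ell(h)+J\varphi$. The operator $J$ is formally self-adjoint, and $J\varphi=0$ precisely when the normal part of $\varphi X$ is a Jacobi field. On the ends $J=\Delta+O(r^{-2})\nabla^2+O(r^{-3})\nabla$. Also, $|\ell(h)|\leq C\|h\|_1r^{-1-\tau}$.

For a Euclidean Killing field $K$, define $Z_K$ by requiring that $K-Z_KX$ be tangent to $\Sigma$. Then $JZ_K=0$. Set
\[
\fk=\operatorname{span}\{e_1,\,e_2,\,e_3\times x\},\qquad\sK=\{Z_K:K\in\fk\}.
\]
We have $(Z_{e_3})_i=1$, while $(Z_K)_i=-K\cdot\nabla U_i=O_2(r^{-1})$ for $K\in\fk$. Fix a smooth function $\chi_0\geq0$, not identically zero, supported in the interior of $\Sigma^c$. By unique continuation, $\int\chi_0ZZ'$ is an inner product on $\sK$.

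Unless stated otherwise, the positive constants $C$ and $c$ depend only on $\tau$, on $\Sigma$ and on the choices just made. In the proofs of Theorems \ref{thm:main}, \ref{thm:cat} and \ref{thm:schw} they may also depend on $(M,g)$.

\section{A finite-dimensional reduction}\label{sec:red}

\subsection{Preliminaries on minimal graphs}

Let $M_h(w)$ be the operator defined as in \eqref{eq:defH} for the graph $z=w(y)$, so that $H(h,\varphi)_i=M_h(U_i+\varphi_i)$. It has the form
\begin{equation}\label{eq:M}
M_h(w)=\mathsf A(h,\nabla w)\cdot\nabla^2w+\mathsf B(h,\nabla w)\cdot\partial h .
\end{equation}
Here $h$ and $\partial h$ are evaluated at $(y,w(y))$, the coefficients are smooth functions, and $\mathsf A(0,p)=I+O(|p|^2)$.

Suppose that $\|h\|_2+\|v\|_{\sW^2_{1-2\gamma}}\leq\eps$, with $\eps$ small, and that $|\nabla w|\leq2$. Then
\[
|h|+r|\partial h|+r^2|\partial^2h|+|\nabla v|\leq C\eps r^{-2\gamma}
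\]
at every height. Differentiating \eqref{eq:M}, we find that the linearized operators satisfy
\begin{multline}\label{eq:key}
\big|\big(DM_h(v+w)-DM_0(w)\big)\psi\big|\leq C\eps r^{-2\gamma}|\nabla^2\psi|\\
+C\big(|\nabla^2v|+\eps r^{-2\gamma}|\nabla^2w|+\eps r^{-1-2\gamma}\big)\big(|\nabla\psi|+r^{-1}|\psi|\big).
\end{multline}

\begin{lemma}\label{lem:plane}
If $\|h\|_2$ is small enough, then a fixed small ball of $\sW^2_{1-2\gamma}(\R^2)$ contains exactly one function $v=v[h]$ with $M_h(v)=0$ and $v(0)=0$. It is smooth, and $\|v\|_{\sW^2_{1-2\gamma}}\leq C\|h\|_2$. If such tensors $h_j$ converge to $h$ in $C^1_{loc}$, then $v[h_j]\to v[h]$ in $C^1_{loc}$.
\end{lemma}

\begin{proof}
Since $0<1-2\gamma<1$, the operator $\Delta:\sW^2_{1-2\gamma}(\R^2)\to\sW^0_{-1-2\gamma}(\R^2)$ is onto and its kernel consists of the constants \cite{McO79, LMcO85}. We have $|M_h(0)|\leq C\|h\|_2r^{-1-3\gamma}$. By \eqref{eq:key} with $w=0$, the operator $DM_h(v)-\Delta$ has norm at most $C(\|h\|_2+\|v\|)$ between these spaces. The contraction principle gives existence, uniqueness and the estimate, and smoothness follows from elliptic regularity.

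Any subsequence of $v[h_j]$ has a further subsequence that converges weakly and in $C^1_{loc}$. Since \eqref{eq:M} is affine in the second derivatives, the limit solves the equation for $h$. By uniqueness it is $v[h]$.
\end{proof}

\subsection{Solving the equation modulo the cokernel}

Let $\sX$ be the space of functions $u\in W^{2,4}_{loc}(\Sigma)$ such that
\begin{equation}\label{eq:X}
u_i-\alpha\log|y|-\beta_i\in\sW^2_{-\gamma}\quad(1\leq i\leq n),\qquad\sum_i\beta_i=0,
\end{equation}
for some real numbers $\alpha,\beta_1,\dots,\beta_n$. It is essential that $\alpha$ does not depend on $i$. The space $\sX$ is the direct sum of $\sW^2_{-\gamma}(\Sigma)$ and of a space of dimension $n$, and we norm it accordingly. Set
\[
\sX^\perp=\Big\{u\in\sX:\int_\Sigma\chi_0uZ=0\ \text{ for all }Z\in\sK\Big\},\qquad\sY=\sW^0_{-2-\gamma}(\Sigma).
\]

\begin{lemma}\label{lem:linear}
The map $(u,\zeta)\mapsto Ju-\chi_0\zeta$ is an isomorphism from $\sX^\perp\times\sK$ onto $\sY$.
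\end{lemma}

\begin{proof}
In logarithmic polar coordinates on each end, $|y|^2J$ is asymptotic to the Laplacian of the cylinder. By \cite{LMcO85}, $J:\sW^2_d\to\sW^0_{d-2}$ is Fredholm for $d\notin\mathbb Z$. Its indices at $d=\gamma$ and $d=-\gamma$ differ by $2n$, each end contributing the solutions $1$ and $\log|y|$, and they are opposite by formal self-adjointness. Thus the index at $-\gamma$ is $-n$, and $J:\sX\to\sY$ has index zero.

Let $u\in\sX$ solve $Ju=0$. Integration by parts gives $0=\int Z_{e_3}Ju=2\pi n\alpha$, so $u$ is bounded. By non-degeneracy, $u\in bZ_{e_3}+\sK$ for some $b\in\R$, and $nb=\sum\beta_i=0$. Hence the kernel is $\sK$.

Elements of $\sK$ are $O_2(r^{-1})$, so another integration by parts shows that $\int ZJu=0$ for all $u\in\sX$ and $Z\in\sK$. As the index is zero, the range of $J$ is exactly the annihilator of $\sK$. Finally, $\sX^\perp$ is a complement of the kernel and $\chi_0\sK$ is a complement of the range.
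\end{proof}

We say that a pair $(h,v)\in\sE^2\times\sW^2_{1-2\gamma}(\R^2)$ is \textsl{$\eps$-admissible} if $M_h(v)=0$ and $\|h\|_2+\|v\|\leq\eps$. We do not require $v(0)=0$. Fix a radial cut-off function $\chi$ vanishing near $\{|y|\leq\rho\}$ and equal to one on $\{|y|\geq2\rho\}$. Let $\hat v$ be the function on $\Sigma$ which vanishes on the core and has $\hat v_i=\chi v$ for every $i$.

\begin{proposition}\label{pro:LS}
There are $\eps_0,\eps_1>0$ with the following property. If $(h,v)$ is $\eps$-admissible and $\eps\leq\eps_0$, there is a unique $(u,\zeta)\in\sX^\perp\times\sK$ with $\|u\|\leq\eps_1$ such that
\begin{equation}\label{eq:LS}
H(h,\varphi)=\chi_0\zeta,\qquad\text{where }\varphi=\hat v+u.
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $\|u\|+|\zeta|\leq C\eps<\eps_1$, and $\Sigma_\varphi$ is a smooth $C\eps$-perturbation of $\Sigma$;
\item[(ii)] $\big|\int_\Sigma\chi_0\zeta Z-\int_\Sigma\ell(h)Z\big|\leq C\eps^2|Z|$ for all $Z\in\sK$;
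\item[(iii)] $\zeta$ is continuous with respect to $C^1_{loc}$ convergence of $\eps_0$-admissible pairs.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\mathcal N(u)=H(h,\hat v+u)-Ju$. We claim that, for small $u\in\sX$,
\begin{equation}\label{eq:contr}
\|\mathcal N(0)\|_{\sY}\leq C\eps,\qquad\|D\mathcal N(u)\psi\|_{\sY}\leq C(\eps+\|u\|_{\sX})\|\psi\|_{\sX}.
\end{equation}
On a compact part of $\Sigma$ this follows from $W^{2,4}\subset C^1$, since $H$ is quasilinear. On $\{|y|\geq2\rho\}$, the functions $U_i,u_i,\psi_i$ belong to
\[
\sL=\operatorname{span}\{1,\log|y|\}\oplus\sW^2_{-\gamma},
\]
and every $w\in\sL$ satisfies
\[
|\nabla w|+r^{-1}|w|\leq C\|w\|_{\sL}\,r^{-1+\gamma/2},\qquad\|\nabla^2w\|_{\sW^0_{-2+\gamma}}\leq C\|w\|_{\sL}.
\]
Hence \eqref{eq:key} shows that $DM_h(v+w)-DM_0(w):\sL\to\sW^0_{-2-\gamma}$ has norm at most $C\eps$ when $w=sU_i+u_i$ and $0\leq s\leq1$. Since $M_h(v)=M_0(U_i)=M_0(0)=0$, we have
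\[
M_h(v+U_i)=\int_0^1\big(DM_h(v+sU_i)-DM_0(sU_i)\big)U_i\,ds,
\]
which gives the first inequality in \eqref{eq:contr}. For the second, it remains to note that $M_0:\sL\to\sW^0_{-2-\gamma}$ is smooth, so that $DM_0(U_i+u_i)-DM_0(U_i)$ has norm at most $C\|u\|_{\sX}$.

Lemma \ref{lem:linear}, \eqref{eq:contr} and the contraction principle yield $(u,\zeta)$ and the estimate in (i). Smoothness follows from elliptic regularity. The part of $\Sigma_\varphi$ over $\{|y|\leq2\rho\}$ is $C^1$-close to the corresponding compact part of $\Sigma$, and is therefore embedded. On the ends, both $v$ and the logarithmic term cancel in differences, so that
\[
|\varphi_i-\varphi_{i+1}|=|u_i-u_{i+1}|\leq C\eps .
\]
By \eqref{eq:gap} the ends remain disjoint. This proves (i).

For (ii), write $H(h,\varphi)=J\varphi+\ell(h)+\mathcal Q$. We have $|\varphi|+r|\nabla\varphi|\leq C\eps r$, so Taylor's formula in \eqref{eq:M}, and in its analogue on the core, gives
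\[
|\mathcal Q|\leq C\eps|\nabla^2\varphi|+C\eps^2r^{-1-\tau}.
\]
Thus $\|\mathcal Q\|_{\sW^0_{-1-2\gamma}}\leq C\eps^2$. Since $Z=O(r^{-1})$, we get $\int|\mathcal QZ|\leq C\eps^2|Z|$. Furthermore $\int ZJ\varphi=0$, because the boundary terms on $\{|y|=s\}$ are $O(s^{-2\gamma})$. This proves (ii).

Assertion (iii) follows from weak compactness and uniqueness, as in Lemma \ref{lem:plane}.
\end{proof}

\subsection{Catenoids of large neck}

\begin{proof}[Proof of Theorem \ref{thm:cat}]
Let $\Sigma=\{|y|=\cosh z\}$. Its Gauss map identifies its bounded Jacobi fields with the solutions of $\Delta_{S^2}f+2f=0$, so it is non-degenerate. We make all the choices above invariant under the group $SO(2)$ of rotations about the vertical axis. The map $\xi\mapsto Z_\xi$ identifies the plane of horizontal vectors with $\sK$, equivariantly.

Let $h$ be obtained by multiplying $(g_{jl}-\delta_{jl})(\lambda x)$ by a cut-off function which vanishes on $B_{1/4}$ and equals one outside $B_{1/2}$. Then $\|h\|_2\leq C\lambda^{-\tau}$. For large $\lambda$ and $Q\in SO(3)$, apply Proposition \ref{pro:LS} to $(Q^*h,v[Q^*h])$, and write the resulting element of $\sK$ as $Z_{\xi(Q)}$ with $\xi(Q)\perp e_3$.

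The map $\xi$ is continuous, by Lemma \ref{lem:plane} and Proposition \ref{pro:LS}(iii). By uniqueness, $\xi(QQ')=(Q')^{-1}\xi(Q)$ for $Q'\in SO(2)$. Therefore
\[
Qe_3\longmapsto Q\,\xi(Q)
\]
is a well-defined continuous tangent vector field on $S^2$, and so it has a zero. For the corresponding $Q$, the surface $Q(\Sigma_\varphi)$ is minimal for $\delta+h$. It avoids $\overline B_{1/2}$, so $\Gamma_\lambda=\lambda Q(\Sigma_\varphi)$ is minimal in $(M,g)$.
\end{proof}

\section{An existence result for general models}\label{sec:general}

Given $t\in(0,1/2]$ and $\sigma=(\xi,\theta)\in\R^2\times S^1$, consider the similarity
\[
S_\sigma(x)=(\xi,0)+t\,Q_\theta x,
\]
where $Q_\theta$ is the rotation by the angle $\theta$ about the vertical axis. We keep $t$ fixed and let $\sigma$ range over the solid torus $G_R=\{|\xi|\leq R\}\times S^1$, with $R\geq1$. For a pair $(h,v)$ set
\[
h_\sigma=t^{-2}S_\sigma^*h,\qquad v_\sigma(y)=t^{-1}v(\xi+tQ_\theta y).
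\]
If $M_h(v)=0$, then $M_{h_\sigma}(v_\sigma)=0$. The weights at $x$ and at $S_\sigma x$ agree up to a factor of at most $CR/t$. Hence there is an absolute exponent $k_0$ such that
\begin{equation}\label{eq:loss}
\|h_\sigma\|_2\leq C(R/t)^{k_0}\|h\|_2,\qquad\|v_\sigma\|_{\sW^2_{1-2\gamma}}\leq C(R/t)^{k_0}\|v\|_{\sW^2_{1-2\gamma}}\qquad(\sigma\in G_R).
\end{equation}

We first work with compactly supported $h$, and obtain estimates that do not depend on the support. For such $h$, the first-order change in the area of $S_\sigma\Sigma$ is
\[
P_h(\sigma)=\frac12\int_{S_\sigma\Sigma}\tr^{\top}\!h\;dA,
\]
where $\tr^\top$ is the Euclidean trace on the tangent plane. A tangent vector $\dot\sigma$ at $\sigma$ corresponds to the field $K=(dS_\sigma)^{-1}\dot S_\sigma\in\fk$. This correspondence is an isomorphism, and $|K|\leq C|\dot\sigma|/t$. By the definition of $\ell$,
\begin{equation}\label{eq:dP}
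dP_h(\dot\sigma)=-t^2\int_\Sigma\ell(h_\sigma)Z_K,\qquad\text{and so}\qquad|dP_h|\leq C\|h_\sigma\|_2 .
\end{equation}

\subsection{The reduced area}

\begin{lemma}\label{lem:var}
Let $h$ have compact support, and suppose that $(h_\sigma,v_\sigma)$ is $\eps$-admissible for all $\sigma\in G_R$, where $\eps\leq c$ is small. Let $u_\sigma,\zeta_\sigma,\varphi_\sigma$ be given by Proposition \ref{pro:LS}. Then there is $\Phi\in C^1(G_R)$ such that
\[
|d\Phi-dP_h|\leq C\eps^2,
\]
and $\zeta_\sigma=0$ at every interior critical point of $\Phi$.
\end{lemma}

\begin{proof}
Outside a large disc, $v$ solves the Euclidean minimal surface equation. It therefore has an expansion $v=a_0\log|y|+b_0+\cdots$ as in \eqref{eq:ends}. Consequently $v_\sigma|_{\{|y|\geq2\rho\}}$ is a $C^1$ function of $\sigma$ with values in $\sL$, and $(\sigma,u)\mapsto H(h_\sigma,\hat v_\sigma+u)$ is $C^1$ with values in $\sY$. By the implicit function theorem, $\sigma\mapsto(u_\sigma,\zeta_\sigma)$ is $C^1$. We shall need no estimate on its derivative.

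Let $\Gamma_\sigma=S_\sigma(\Sigma_{\varphi_\sigma})$, and define $Z^\sigma_K$ by requiring that $K-Z_K^\sigma X$ be tangent to $\Sigma_{\varphi_\sigma}$. On the support of $\chi_0$ we have $Z_K^\sigma=Z_K+O(\eps|K|)$. Consider the continuous 1-form on $G_R$ given by
\[
\omega(\dot\sigma)=-t^2\int_\Sigma\chi_0\,\zeta_\sigma Z_K^\sigma .
\]
By Proposition \ref{pro:LS} and \eqref{eq:dP}, $|\omega-dP_h|\leq C\eps^2$. Suppose that $\omega$ vanishes at $\sigma$, and choose $K$ with $Z_K=\zeta_\sigma$ and $|K|\leq C|\zeta_\sigma|$. Then $\int\chi_0\zeta_\sigma^2\leq C\eps|\zeta_\sigma|^2$, so $\zeta_\sigma=0$. It remains to prove that $\omega$ is exact.

The ends of $\Gamma_\sigma$ are graphs of functions $V_i=A_i\log|y|+B_i+O_1(|y|^{-\gamma})$, and the $\sigma$-derivative of the remainder is $O(|y|^{-\gamma})$. In this paragraph the implied constants may depend on $h$, $v$, $t$ and $R$. In terms of the coefficients \eqref{eq:X} of $u_\sigma$,
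\[
A_i=a_0+t(a_i+\alpha),\qquad B_i=b_0+t(b_i+\beta_i)-t(a_i+\alpha)\log t .
\]
Pulled back by $S_\sigma$, the velocity of $\Gamma_\sigma$ is $(Z^\sigma_K+\dot\varphi_\sigma)X$ up to a tangent field. We have $\int\chi_0\zeta_\sigma\dot\varphi_\sigma=0$, since $\varphi_\sigma=u_\sigma$ on the core and $\dot u_\sigma\in\sX^\perp$. The first variation formula and \eqref{eq:LS} thus give
\begin{align*}
d\Area_{\delta+h}\big(\Gamma_\sigma\cap\{|y|\leq s\}\big)&=\omega+\sum_i\int_{|y|=s}\frac{\partial_{|y|}V_i}{\sqrt{1+|\nabla V_i|^2}}\;dV_i\\
&=\omega+2\pi\log s\sum_iA_i\,dA_i+2\pi\sum_iA_i\,dB_i+o(1)
\end{align*}
as $s\to\infty$, uniformly on $G_R$. Here $d$ is the differential in $\sigma$. The form $\sum A_i\,dA_i$ is exact. By \eqref{eq:balance} and \eqref{eq:X} we have $\sum B_i=nb_0-nt\alpha\log t$, so that
\[
\sum_iA_i\,dB_i=t\sum_ia_i\,dB_i-nt\log t\,(a_0+t\alpha)\,d\alpha
\]
is exact as well. Hence $\omega$ is a uniform limit of differentials of $C^1$ functions, and is therefore the differential of a $C^1$ function $\Phi$.
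\end{proof}

\subsection{Oscillation of the leading term}

The integrand of $P_h$ over a graph $z=w(y)$ is $f^h(y,w,\nabla w)\,dy$, where
\[
f^h(y,z,p)=\frac12\Big(W\tr h-\frac{h_{33}-2h_{3j}p_j+h_{jl}p_jp_l}{W}\Big),\qquad W=\sqrt{1+|p|^2}.
\]
Here $j,l$ are summed over $\{1,2\}$. At $p=0$ we have
\begin{equation}\label{eq:f0}
f^h=\tfrac12(h_{11}+h_{22}),\qquad f^h_{p_j}=h_{3j},\qquad\tr f^h_{pp}=2h_{33}.
\end{equation}

\begin{lemma}\label{lem:far}
For $h$ of compact support, $t\in(0,1/2]$ and $R\geq4\rho^2$,
\[
\osc_{\partial G_R}P_h\leq C\|h\|_2\,R^{-\tau/3}.
\]
\end{lemma}

\begin{proof}
Assume $\|h\|_2=1$ and $|\xi|=R$, and put $f=f^h$ and $d=|y-\xi|$. Over $\{d\geq\rho\}$, the surface $S_\sigma\Sigma$ consists of the graphs of the functions
\[
w_i=ta_i\log(d/t)+tb_i+O_1(t^2d^{-1}).
\]
Uniformly in $t$ we have $|w_i|\leq C\log d$ and $|\nabla w_i|\leq C/d$. By \eqref{eq:balance} we also have $\sum w_i=O_1(d^{-1})$. We subtract the constant $n\int_{\R^2}f(y,0,0)\,dy$ from $P_h$ and split the plane into three regions.

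Over $\{d\leq\rho\}$ the area of $S_\sigma\Sigma$ is bounded and $|h|\leq CR^{-\tau}$. This region contributes $O(R^{-\tau})$.

Over $\{d\geq\rho,\ |y|\geq\sqrt R\}$ we expand $f$ to first order in $(z,p)$ with a quadratic remainder. The linear terms only involve $\sum w_i$, and we obtain
\[
\Big|\sum_if(y,w_i,\nabla w_i)-nf(y,0,0)\Big|\leq C|y|^{-\tau}\big(|y|^{-2}+d^{-2}\big)\log^2d .
\]
The integral of the right-hand side over this region is at most $CR^{-\tau/2}\log^3R$.

Over $\{|y|\leq\sqrt R\}$, set $z_i=ta_i\log(R/t)+tb_i$. Then $|w_i-z_i|\leq Cr/R$ and $|\nabla w_i|\leq C/R$, so that
\[
|f(y,w_i,\nabla w_i)-f(y,z_i,0)|\leq Cr^{-\tau}/R .
\]
This error has integral at most $CR^{-\tau/2}$. The numbers $z_i$ are the same for all $\sigma\in\partial G_R$, and the lemma follows.
\end{proof}

The next lemma shows that $P_h$ detects curvature. Let
\[
q(h)=\Big(\partial_j\partial_zh_{3j}-\tfrac12\Delta_yh_{33}-\tfrac12\partial_z^2(h_{11}+h_{22})\Big)(0).
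\]
This is the linearization in $h$ of $\Ric_{\delta+h}(e_3,e_3)$ at the origin.

\begin{lemma}\label{lem:near}
Let $h$ have compact support. There is a number $B(h)$, independent of $t\in(0,1/2]$, such that with $T=\log(1/t)$
\[
\Big|\,t^{-2}\Delta_\xi P_h(0,0)+2\pi\fa\,q(h)\,T-B(h)\Big|\leq C\|h\|_5\,tT^4 .
\]
\end{lemma}

\begin{proof}
Assume $\|h\|_5=1$. Put $k=\Delta_yh$ and $f=f^k=\Delta_yf^h$, so that
\[
\Delta_\xi P_h(0,0)=\frac12\int_{t\Sigma}\tr^\top k\,dA.
\]
The derivatives of $k$ up to order three are bounded by $Cr^{-2-\tau}$. We write $I\simeq I'$ if $I-I'=t^2B+O(t^3T^4)$ for some $B$ independent of $t$. Derivatives of $f$ written without arguments are evaluated at $(y,0,0)$. Since $f$ is a horizontal Laplacian of a function compactly supported in $y$,
\begin{equation}\label{eq:meanzero}
\int_{\R^2}f(y,0,0)\,dy=\int_{\R^2}f_{zz}\,dy=0 .
\end{equation}

Freezing $k$ at the origin shows that the integral over $t\Sigma^c$ is $\simeq0$, and likewise that $\int_{|y|\leq t\rho}f(y,0,0)\,dy\simeq0$. With $w_i(y)=tU_i(y/t)$, we therefore have
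\[
\Delta_\xi P_h(0,0)\simeq\int_{|y|\geq t\rho}\sum_i\big(f(y,w_i,\nabla w_i)-f(y,0,0)\big)\,dy .
\]
On this domain,
\begin{equation}\label{eq:wi}
w_i=t\big(a_iT+a_i\log|y|+b_i\big)+O_1(t^2|y|^{-1}),\qquad\sum_iw_i=O_1(t^3|y|^{-2}),
\end{equation}
where the second estimate uses \eqref{eq:balance}. In particular $|w_i|\leq Ct\log(|y|/t)$ and $|\nabla w_i|\leq Ct/|y|$. We use the expansion
\begin{multline*}
f(y,z,p)-f(y,0,0)=\big(f(y,0,p)-f(y,0,0)\big)+zf_z+zf_{zp}\cdot p+\tfrac12z^2f_{zz}\\
+O\big(r^{-2-\tau}(|z||p|^2+z^2|p|+|z|^3)\big).
\end{multline*}
The remainder contributes at most
\[
Ct^3\int_{|y|\geq t\rho}r^{-2-\tau}(1+|y|^{-2})\log^3(|y|/t)\,dy\leq Ct^3T^4 .
\]
We consider the other four terms in turn.

For the first, put $Y=y/t$. By \eqref{eq:ends} and \eqref{eq:balance},
\[
\sum_i\big(f(y,0,\nabla U_i(Y))-f(y,0,0)\big)=\frac{\fa}{2}\,\frac{f_{p_jp_l}Y_jY_l}{|Y|^4}+E(y,Y),
\]
where the function $E$ does not depend on $t$ and $|E|+|\partial_yE|\leq C|Y|^{-3}$. Since $|E(tY,Y)-E(0,Y)|\leq C\min\{1,t|Y|\}|Y|^{-3}$, the integral of $E$ is
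\[
t^2\int_{|Y|\geq\rho}E(0,Y)\,dY+O(t^3T)\simeq0.
\]
Integrating the leading part in polar coordinates, we see that the first term contributes
\[
\simeq\frac\pi2\,\fa\,t^2T\,\tr f_{pp}(0,0,0).
\]

The second term contributes $O(t^3T)$, by the estimate on $\sum w_i$ in \eqref{eq:wi}.

In the third and fourth terms we replace $w_i$ by $t(a_iT+a_i\log|y|+b_i)$ and extend the integrals to $\R^2$. By \eqref{eq:wi}, the error is $O(t^3T^2)$. In the fourth term, the constant multiples of $\int f_{zz}$ vanish by \eqref{eq:meanzero}. The joint contribution of these two terms is therefore
\begin{align*}
&\simeq\fa\,t^2T\int_{\R^2}\Big(f_{zp}\cdot\frac{y}{|y|^2}+f_{zz}\log|y|\Big)dy\\
&=\fa\,t^2T\int_{\R^2}\big(f_{zz}-\dv_yf_{zp}\big)\log|y|\,dy
=2\pi\fa\,t^2T\,\big(f^h_{zz}-\dv_yf^h_{zp}\big)(0,0,0).
\end{align*}
The last step uses $f=\Delta_yf^h$ and $\Delta\log|y|=2\pi\delta_0$.

Adding up and using \eqref{eq:f0}, we conclude that
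\[
\Delta_\xi P_h(0,0)\simeq\fa\,t^2T\Big(\pi\Delta_yh_{33}+\pi\partial_z^2(h_{11}+h_{22})-2\pi\partial_j\partial_zh_{3j}\Big)(0)=-2\pi\fa\,q(h)\,t^2T.\qedhere
\]
\end{proof}

\subsection{An existence criterion}

We now drop the assumption of compact support. It is important for Theorem \ref{thm:main} that the smallness required below is polynomial in $\mu$.

\begin{proposition}\label{pro:crit}
There are $N=N(\tau)\geq1$ and $\mu_0=\mu_0(\tau,\Sigma)>0$ with the following property. Let $0<\mu\leq\mu_0$, and let $h_0\in\sE^5$ satisfy
\[
\|h_0\|_5\leq1,\qquad|q(h_0)|\geq\mu .
\]
Then one can choose $t\in\{\mu^2,\mu^2/2\}$ so that, whenever $h\in\sE^2$ and
\[
0<\eps\leq\mu^N,\qquad\|h-\eps h_0\|_2\leq\mu^N\eps,
\]
the manifold $(\R^3,\delta+h)$ contains a minimal surface $\Gamma=S_\sigma(\Sigma_\varphi)$, where $\Sigma_\varphi$ is a $\mu^{1-N}\eps$-perturbation of $\Sigma$. Moreover,
\begin{equation}\label{eq:slab}
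\Gamma\cap\{|y|\leq10\}\subset\{|z|\leq\mu\}.
\end{equation}
\end{proposition}

\begin{proof}
Throughout, $\mu_0$ is taken small enough to absorb constants. Set $R=\mu^{-54/\tau}$. For either value of $t$, the factor in \eqref{eq:loss} is at most $\mu^{-N_0}$ for some $N_0=N_0(\tau)$. We take
\[
N=2N_0+54/\tau+17 .
\]
Let $\vartheta$ be a compactly supported cut-off function equal to one near the origin. For $j\geq1$ set $h^j=\vartheta(\cdot/j)h$ and $h_0^j=\vartheta(\cdot/j)h_0$. These truncations increase the norms $\|\cdot\|_2$ and $\|\cdot\|_5$ by a factor independent of $j$, and they do not change $q$.

Apply Lemma \ref{lem:near} to $h_0^j$ with $t=\mu^2$ and with $t=\mu^2/2$, and subtract. The two values of $t^{-2}\Delta_\xi P_{h_0^j}(0,0)$ differ by at least
\[
2\pi\fa\mu\log2-C\mu^2|\log\mu|^4\geq c\mu .
\]
So $|\Delta_\xi P_{h_0^j}(0,0)|\geq c\mu^5$ for one of the two values of $t$. Passing to a subsequence, we may assume that this value does not depend on $j$. This fixes $t$ in terms of $h_0$ and $\mu$ alone.

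The area of $t\Sigma$ in any ball of radius $s$ is at most $n\pi s^2$. Hence the third derivatives of $P_{h_0^j}$ in $\xi$ are bounded by $C$. Take a second difference in a suitable coordinate direction, with step a small multiple of $\mu^5$. This gives the first of the inequalities
\begin{equation}\label{eq:osc}
\osc_{G_R}P_{h_0^j}\geq c\mu^{15},\qquad\osc_{\partial G_R}P_{h_0^j}\leq C\mu^{18},
\end{equation}
and the second is Lemma \ref{lem:far}.

By Lemma \ref{lem:plane} and \eqref{eq:loss}, the pairs $(h^j_\sigma,v[h^j]_\sigma)$ are $C\mu^{-N_0}\eps$-admissible for all $\sigma\in G_R$. Let $\Phi_j$ be the function given by Lemma \ref{lem:var}. Applying \eqref{eq:dP} to $h^j-\eps h_0^j$, we get
\[
\osc_{G_R}\big(\Phi_j-\eps P_{h_0^j}\big)\leq CR\big(\mu^{-2N_0}\eps^2+\mu^{N-N_0}\eps\big)\leq C\mu^{17}\eps .
\]
Together with \eqref{eq:osc}, this shows that
\[
\osc_{G_R}\Phi_j>\osc_{\partial G_R}\Phi_j .
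\]
Therefore the maximum or the minimum of $\Phi_j$ is attained at an interior point $\sigma_j$, and the corresponding $\zeta$ vanishes.

Along a subsequence, $\sigma_j\to\sigma\in G_R$. By Lemma \ref{lem:plane} and Proposition \ref{pro:LS}(iii), the solution of \eqref{eq:LS} for $(h_\sigma,v[h]_\sigma)$ has $\zeta=0$. Thus $\Gamma=S_\sigma(\Sigma_\varphi)$ is minimal for $\delta+h$. The size of the perturbation is at most $C\mu^{-N_0}\eps\leq\mu^{1-N}\eps$.

Finally, points of $\Gamma$ coming from the core have $|z|\leq Ct$. Points coming from the ends and lying over $\{|y|\leq10\}$ satisfy
\[
|z|\leq|v[h](y)|+Ct\log\frac{R+10}{t}\leq C\eps+C\mu^2|\log\mu|\leq\mu .
\]
This proves \eqref{eq:slab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schw}]
Take $\tau=1/2$ and rotate the coordinates so that $\nu=e_3$. Let $\psi$ be a cut-off function which vanishes on $B_{1/4}(-e_3)$ and equals one outside $B_{1/2}(-e_3)$. Set
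\[
h_0=b\,\psi\,|x+e_3|^{-1}\delta,
\]
where the constant $b$ has the sign of $m$ and is chosen so that $\|h_0\|_5=1$. A direct computation gives $q(h_0)=-b$. Fix $\mu=\min\{\mu_0,|b|,1/4\}$, and let $t$ be given by Proposition \ref{pro:crit}.

Put $L=\lambda/t$, $\eps=2m/(bL)$ and
\[
h_{jl}(x)=\psi(x)\,(g_{jl}-\delta_{jl})\big(L(x+e_3)\big).
\]
Then $\|h-\eps h_0\|_2=o(\eps)$ as $\lambda\to\infty$, uniformly in $\nu$. For large $\lambda$, Proposition \ref{pro:crit} yields a minimal surface $\Gamma$, which avoids $\overline B_{1/2}(-e_3)$ by \eqref{eq:slab}. The surface $\Gamma_{\lambda,\nu}=L(\Gamma+e_3)$ has the required properties.
\end{proof}

\subsection{Coordinates adapted to the curvature}

In a general end the curvature may be much smaller than the given coordinates suggest, so that Proposition \ref{pro:crit} does not apply in those coordinates. The following lemma remedies this. It is an elementary quantitative relative of the construction of coordinates at infinity in \cite{BKN89}.

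\begin{lemma}\label{lem:gauge}
Let $g=\delta+O_8(\eps|x|^{-\tau})$ be a metric on $\{|x|\geq1\}$, with $\eps$ small. Suppose that $\Rm=O_5(\kappa|x|^{-2-\tau})$ for some $\kappa\geq0$. Then there is a diffeomorphism $\Psi$ of $\R^3$ such that $\Psi$ and $\Psi^{-1}$ are $2$-Lipschitz, the set $D=\Psi(\overline B_1)$ is convex and contained in $B_2$, and
\[
\Psi_*g=\delta+O_5(\kappa\langle x\rangle^{-\tau})\qquad\text{on }\R^3\setminus D .
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa\leq C\eps$. Write $s=|x|$. The Gram--Schmidt process gives an orthonormal coframe $\theta_0=dx+O_8(\eps s^{-\tau})$, viewed as an $\R^3$-valued 1-form. Its connection matrix, defined by $d\theta_0=-\omega_0\wedge\theta_0$, satisfies $\omega_0=O_7(\eps s^{-1-\tau})$. Solve
\[
\partial_sQ=Q\,\omega_0(\partial_s),\qquad Q\to I\ \text{ as }s\to\infty .
\]
Then $Q=I+O_7(\eps s^{-\tau})$ takes values in $SO(3)$. The orthonormal coframe $\theta=Q\theta_0$ has connection matrix $\omega=O_6(\eps s^{-1-\tau})$, with $\omega(\partial_s)=0$.

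Regard $\omega$ as an $s$-dependent 1-form on $S^2$. It tends to zero as $s\to\infty$, and its $s$-derivative is the contraction of the curvature form with $\partial_s$. Integrating from infinity, we obtain $\omega=O_5(\kappa s^{-1-\tau})$ in Cartesian components. Hence
\[
d\theta=O_5(\kappa s^{-1-\tau}).
\]

On the unit sphere, define $\Psi:S^2\to\R^3$ by requiring that it have mean zero and that $\theta|_{S^2}-d\Psi$ be coclosed for the round metric. Extend it to $\{s\geq1\}$ by $\partial_s\Psi=\theta(\partial_s)$, and set $\beta=\theta-d\Psi$. There are no harmonic 1-forms on $S^2$, so elliptic estimates give $\|\beta|_{S^2}\|_{C^5}\leq C\kappa$. Moreover $\beta(\partial_s)=0$, and the $s$-derivative of $\beta$, as a form on $S^2$, is the contraction of $d\theta$ with $\partial_s$. Integrating from $s=1$ and using $\tau<1$, we obtain $\beta=O_5(\kappa s^{-\tau})$. Therefore
\[
g=|d\Psi+\beta|^2=\Psi^*\delta+O_5(\kappa s^{-\tau}),\qquad d\Psi=dx+O_5(\eps s^{-\tau}).
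\]

Extend $\Psi-\mathrm{id}$ smoothly to the unit ball, with $C^2$ norm there at most $C\eps$. Then $|d\Psi-I|\leq C\eps$ on $\R^3$, so $\Psi$ is a diffeomorphism with the stated Lipschitz bounds. The surface $\Psi(S^2)$ is $C^2$-close to the unit sphere, and so it bounds a convex body in $B_2$.
\end{proof}

\subsection{Completing the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $g$ is flat for large $|x|$. By Lemma \ref{lem:gauge} with $\kappa=0$, the exterior of any large coordinate sphere is isometric to the complement of a compact set in $\R^3$. A suitable translate of a large dilation of $\Sigma$ avoids this set, and we are done.

We may therefore assume that the bounded function $F(x)=|x|^{2+\tau}|\Rm|_g(x)$ is positive at points arbitrarily far out. Let $N$ be as in Proposition \ref{pro:crit}, and set
\[
\eta=\frac1{10N+7},\qquad\kappa(x)=|x|^2|\Rm|_g(x)\leq F(x).
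\]

\textsl{Step 1: choice of a point.} We claim that there are points $p$, arbitrarily far out, such that $F(p)>0$ and
\begin{equation}\label{eq:pick}
F\leq2F(p)\quad\text{on}\quad\Big\{|x|\geq\frac{|p|}{1+\kappa(p)^\eta}\Big\}.
\end{equation}
Start from a distant point $p_0$ with $F(p_0)>0$. If $p_i$ violates \eqref{eq:pick}, choose $p_{i+1}$ in the corresponding region with $F(p_{i+1})>2F(p_i)$. Once $p_0,\dots,p_j$ are chosen, we have $\kappa(p_i)\leq2^{i-j}\sup F$ for $i\leq j$, and so
\[
\prod_{i\leq j}\big(1+\kappa(p_i)^\eta\big)\leq\exp\frac{(\sup F)^\eta}{1-2^{-\eta}}=:\Lambda .
\]
Thus all the points and regions involved lie in $\{|x|\geq|p_0|/\Lambda\}$. The process stops because $F$ is bounded, and the claim follows.

Fix such a point and write $\kappa=\kappa(p)$. Then $0<\kappa\leq C|p|^{-\tau}$. From now on $|p|$ is taken large, and all constants are independent of $p$.

\textsl{Step 2: choice of coordinates.} Rescale the coordinates and the metric so that the region in \eqref{eq:pick} becomes $\{|x|\geq1\}$, keeping the names $g$ and $p$. Then $g=\delta+O_k(\eps'|x|^{-\tau})$ for every $k$, where $\eps'$ is as small as we wish. Furthermore,
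\[
|p|=1+\kappa^\eta,\qquad|\Rm|_g(p)\geq\kappa/4,\qquad|\Rm|_g\leq4\kappa|x|^{-2-\tau}.
\]
Fix an integer $l\geq5/\eta$. For every $s\geq1$, the components of $s^{2+\tau}\Rm(s\,\cdot)$ on $\{1\leq|x|\leq2\}$ have $C^0$ norm at most $C\kappa$ and $C^l$ norm at most $C$. By interpolation,
\[
\Rm=O_5(\kappa^{1-\eta}|x|^{-2-\tau}).
\]
We pass to the coordinates of Lemma \ref{lem:gauge}. Outside the convex body $D$ the metric is now $\delta+e$, with $e=O_5(\kappa^{1-\eta}\langle x\rangle^{-\tau})$. Moreover $\operatorname{dist}(p,D)\geq\kappa^\eta/2$ and $D\subset B_5(p)$.

\textsl{Step 3: choice of a plane.} By convexity, there is a unit vector $\nu_0$ with $(x-p)\cdot\nu_0\leq-\kappa^\eta/2$ on $D$. Hence
\[
(x-p)\cdot\nu\leq-\kappa^\eta/4\quad\text{on }D\qquad\text{whenever }|\nu-\nu_0|\leq\kappa^\eta/20 .
\]
On a spherical cap of radius $b\leq 1$, the supremum of the absolute value of a quadratic form is at least $cb^2$ times its norm. This follows by using homogeneity and taking second differences. In dimension three we have $|\Ric|\geq c|\Rm|$. So one of the unit vectors $\nu$ above satisfies
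\[
|\Ric_p(\nu,\nu)|\geq c\kappa^{1+2\eta}.
\]
After a rigid motion we may assume that $p=0$ and $\nu=e_3$. Then $D\subset B_5\cap\{z\leq-\kappa^\eta/4\}$.

\textsl{Step 4: conclusion.} Let
\[
D'=\overline B_6\cap\{z\leq-\kappa^\eta/8\}.
\]
Choose a cut-off function $\psi$ which vanishes near $D$, equals one outside $D'$, and satisfies $|\partial^j\psi|\leq C\kappa^{-j\eta}$ for $j\leq5$. The tensor $h=\psi e$ is defined on all of $\R^3$, and
\[
\|h\|_5\leq C\kappa^{1-6\eta},\qquad|q(h)|\geq c\kappa^{1+2\eta}-C\kappa^{2-2\eta}.
\]
The last term bounds the nonlinear part of the Ricci tensor at the origin. Set
\[
\eps=\kappa^{1-7\eta},\qquad\mu=\kappa^{10\eta},\qquad h_0=h/\eps .
\]
Our choice of $\eta$ gives $\eps=\mu^N$. For small $\kappa$ we also have $\mu\leq\mu_0$, $\|h_0\|_5\leq1$ and $|q(h_0)|\geq c\kappa^{9\eta}\geq\mu$.

Proposition \ref{pro:crit} now provides a minimal surface $\Gamma$ for $\delta+h$ which is similar to a $\mu$-perturbation of $\Sigma$. Since $\mu<\kappa^\eta/8$, \eqref{eq:slab} shows that $\Gamma$ does not meet $D'$. Hence $\Gamma$ is minimal for $\delta+e$. It corresponds to a complete, properly embedded minimal surface of $(M,g)$ lying in the region in \eqref{eq:pick}. This surface has finite total curvature and quadratic area growth, as noted in Subsection \ref{subs:model}. When the point chosen in Step 1 tends to infinity, that region leaves every compact set and $\mu\to0$. This completes the proof.
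\end{proof}

\section{Metrics with logarithmic decay}\label{sec:slow}

Theorem \ref{thm:CK} is proved in \cite{CK18} under the sole decay condition $g=\delta+o_2(1)$. We show here that this condition does not guarantee the existence of catenoids. The argument combines the classical construction of a stable surface between two ends with an instability phenomenon known for asymptotically conical metrics \cite{CEV17}.

\begin{proposition}
Let $s=|x|$ and $g=ds^2+f(s)^2g_{S^2}$ on $\R^3$, where $f'>0$, $f(s)=s$ near zero and $f(s)=s(1-1/\log s)$ for large $s$. Then $|\partial^j(g-\delta)|=O(s^{-j}/\log s)$ for all $j$, and $(\R^3,g)$ contains no closed minimal surface. Every connected, properly embedded minimal surface of quadratic area growth in $(\R^3,g)$ has exactly one end.
\end{proposition}

\begin{proof}
The decay is immediate. The vector field $Y=f\partial_s$ satisfies $\nabla Y=f'\,\mathrm{Id}$. Its divergence along any surface is thus $2f'>0$, which excludes closed minimal surfaces. For a surface $S$ with unit normal $\mathbf n$, the curvature formulae for warped products give
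\begin{equation}\label{eq:ric}
\Ric(\mathbf n,\mathbf n)=\frac{2|\nabla^Ss|^2}{s^2\log s}+O\Big(\frac1{s^2\log^2s}\Big).
\end{equation}

Suppose that $\Gamma$ is as in the statement and has more than one end. Then $\Gamma$ is the union of two non-compact subsurfaces $E$ and $E'$ meeting along their common compact boundary. We work with coefficients mod $2$. The cycle $\partial E$ bounds no compact chain in $\Gamma$. By the Mayer--Vietoris sequence, it bounds no compact chain in the closure $W$ of one of the two components of $\R^3\setminus\Gamma$.

Minimize area among the chains $(E\cap B_j)+\partial\Omega$, where $\Omega\subset W\cap B_j$ has finite perimeter. Comparison with $\Omega\setminus B_t$ bounds the area of the minimizer in $B_t$ by
\[
\Area(E\cap B_t)+\Area(\partial B_t)\leq Ct^2 .
\]
As $j\to\infty$ along a subsequence, we obtain a chain $S=E+\partial\Omega$ with boundary $\partial E$. It has quadratic area growth and is locally minimizing in $W$. Since $\partial W=\Gamma$ is minimal, it acts as a barrier \cite{MY82, SW89}: away from $\partial E$, the chain $S$ is a smooth two-sided minimal surface, each of whose components is disjoint from $\Gamma$ or contained in it. In either case it is stable, because stability can be tested with non-negative functions.

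By the choice of $W$, the surface $S$ meets every large sphere. The monotonicity formula, applied at a point of $S\cap\partial B_{3t/4}$, gives $\Area(S\cap B_t\setminus B_{t/2})\geq ct^2$ for large $t$. Integrate $\dv_SY=2f'$ between a fixed large sphere and $\partial B_t$. We obtain
\begin{equation}\label{eq:flux}
\int_{S\cap\partial B_t}|\nabla^Ss|\geq ct\qquad\text{for almost every large }t .
\end{equation}

Now test the stability inequality with $\psi(L^{-1}\log s)$, where $\psi$ is supported in $[1/2,3]$ and equals one on $[1,2]$. By \eqref{eq:ric} and the quadratic area growth,
\[
\int_{S\cap\{L\leq\log s\leq2L\}}\frac{|\nabla^Ss|^2}{s^2\log s}\leq\frac C{L^2}\int_{S\cap\{L/2\leq\log s\leq3L\}}\frac1{s^2}\leq\frac CL .
\]
By the coarea formula and \eqref{eq:flux}, the left-hand side is at least $c\log2$. This is a contradiction for large $L$.
\end{proof}

\end{document}
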